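\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem*{question*}{Question}

\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Higgs}{\on{Higgs}}
\newcommand{\Nilp}{\mathcal{N}ilp}
\newcommand{\LocSys}{\on{LocSys}}
\newcommand{\Shv}{\mathsf{Shv}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\IndCoh}{\mathsf{IndCoh}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\msh}{\mu\mathsf{sh}}
\newcommand{\mhom}{\mu hom}
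\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\CT}{\on{CT}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\hl}{\on{hl}}
\newcommand{\act}{\on{act}}
\newcommand{\pr}{\on{pr}}
\renewcommand{\SS}{\on{SS}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\mun}{\boldsymbol{\mu}_n}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}\ }

\begin{document}

\title{Homological mirror symmetry for Hitchin systems of type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

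\begin{abstract}
We prove homological mirror symmetry for the moduli space of stable
$SL_n$-Higgs bundles of degree prime to $n$ on a curve of genus at least two.
Its wrapped Fukaya category, taken in the microsheaf model and twisted by a
primitive $B$-field, is equivalent to the derived category of twisted coherent
sheaves on the $PGL_n$-character variety. For the remaining central
$B$-fields, including the trivial one, we obtain a fully faithful functor.

The geometric Langlands theorem reduces this to a comparison between sheaves
on the stack $\Bun_G$ and microsheaves on the Hitchin manifold, and this
comparison is our main result. We show that every microsheaf on the stable
nilpotent cone comes from an automorphic sheaf. For an arbitrary reductive
group, we also show that microlocalization to the semistable locus is fully
faithful on cuspidal sheaves.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
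\tableofcontents

\section{Introduction}

\subsection{A discrepancy}

Geometric Langlands duality and mirror symmetry for Hitchin systems are often
spoken of as one statement. The difference between them is the subject of this
paper. We begin with the case in which there is no difference.

\subsubsection{The abelian case}

Let $X$ be a compact Riemann surface. Higgs line bundles of degree zero on $X$
are parametrized by $T^*\on{Jac}(X)$. By \cite{Ab}, the wrapped Fukaya category
of this manifold is generated by a cotangent fiber, whose endomorphism algebra
is the group ring of $H_1(X,\bZ)$.

Modules over this ring can be read in three ways: as $A$-branes on the Higgs
moduli space, as locally constant sheaves on $\on{Jac}(X)$, and as
quasi-coherent sheaves on the variety of rank one local systems. Comparing the
first reading with the third is mirror symmetry. Comparing the second with the
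third is geometric class field theory.

\subsubsection{Non-abelian groups}

Hausel and Thaddeus \cite{HT} showed that the Hitchin systems of $SL_n$ and
$PGL_n$ are dual torus fibrations, provided that each carries a $B$-field
recording the degree chosen on the other. Kapustin and Witten \cite{KW}
predicted that $A$-branes on the Hitchin space of $G$ are the same as
$B$-branes on the character variety of $\check G$, and they proposed this as
the origin of geometric Langlands duality.

The second of our three readings also has a non-abelian form, namely the Betti
geometric Langlands conjecture of Ben-Zvi and Nadler \cite{BZN}. It is now a
theorem \cite{GLC1,GLC2,GLC3,GLC4,GLC5}.

\subsubsection{A rough statement of the problem}

That theorem is about sheaves on the stack $\Bun_G$, whose singular supports
lie in the stack of all Higgs bundles. Mirror symmetry is about the Hitchin
manifold, which is obtained by discarding infinitely many strata of unstable
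Higgs bundles. A stable Higgs bundle may have an unstable underlying bundle,
so one cannot reach this manifold by restricting sheaves to an open substack
of $\Bun_G$.

\begin{question*}
Does every $A$-brane on the Hitchin manifold come from an automorphic sheaf?
How much of an automorphic sheaf does the Hitchin manifold remember?
\end{question*}

Evidence for a good answer comes from the work of F\ae rgeman and Raskin
\cite{FR}. They proved that cuspidal sheaves have non-zero Whittaker
coefficients, a result that became an input to the proof of the Langlands
equivalence. Their method was to treat the first Whittaker coefficient as a
microstalk at the point where the Kostant section meets the nilpotent cone
(see also \cite{NT}). For $SL_n$ this point is a \emph{stable} Higgs bundle.
So, after applying Hecke functors, a nilpotent cuspidal sheaf is detected on
the stable locus. We will show that the category itself lives there.

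\subsection{The geometric setting}

\subsubsection{Notation}

Let $X$ be a smooth connected projective complex curve of genus $g\geq 2$, and
fix $x\in X$. Fix $n\geq 2$ and an integer $d$ prime to $n$.

Let $\Bun^d$ be the stack of rank $n$ bundles $E$ with an isomorphism
$\det E\simeq\cO(dx)$. Its cotangent stack $\Higgs^d$ classifies such bundles
with a traceless Higgs field, and $\Nilp\subset\Higgs^d$ is the global
nilpotent cone. The stable locus $\Higgs^{d,s}$ is a $\mun$-gerbe over a smooth
quasi-projective variety $\sM_d$. We write $\beta\in H^2(\sM_d,\mun)$ for the
class of this gerbe.

\subsubsection{The $A$-side}

The real part of the canonical one-form makes $\sM_d$ a Liouville manifold,
whose skeleton is the stable part of $\Nilp$. Consider the category of
microsheaves on $\Higgs^{d,s}$ supported on $\Nilp$ (see \S\ref{ss:msh}). It
splits according to the character by which $\mun$ acts:
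\[
\msh_{\Nilp}(\Higgs^{d,s})=\bigoplus_{e\in\bZ/n}\msh_{\Nilp}(\Higgs^{d,s})_e.
\]
We define
\[
\cW(\sM_d,\beta^e)
\]
to be the category of compact objects in the summand indexed by $e$. This is
the microsheaf model \cite{Na,NS} of the wrapped Fukaya category of $\sM_d$
with $B$-field $\beta^e$.

\begin{rem}\label{r:floer}
For the trivial $B$-field, the comparison of this model with Floer theory is
the theorem of Ganatra--Pardon--Shende \cite[Theorem 1.4]{GPS}; see \cite{Sh}
for the case of Hitchin spaces. That theorem is written without a $B$-field.
We neither prove nor use a twisted version of it. All the theorems below are
statements about microsheaves.
\end{rem}

\subsubsection{The $B$-side}

Let $\LocSys^e$ be the derived stack of Betti $PGL_n$-local systems on $X$
with obstruction class $e\in H^2(X,\mun)=\bZ/n$. The fiber at $x$ of the
universal local system defines a Brauer class $\alpha$ on it. When $e$ is prime
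to $n$, the stack $\LocSys^e$ is the quotient of the smooth affine variety
\[
\Big\{A_1,B_1,\ldots,A_g,B_g\in SL_n \;\Big|\;
\textstyle\prod_i[A_i,B_i]=\exp(2\pi\sqrt{-1}\,e/n)\Big\}\big/PGL_n
\]
by the finite group $\mun^{2g}$. We write $\Coh(\LocSys^e,\alpha^d)$ for the
bounded derived category of $\alpha^d$-twisted coherent sheaves.

\subsection{Statement of the results}

\subsubsection{Mirror symmetry}

\begin{introthm}\label{it:hms}
Let $d$ and $e$ be prime to $n$. There is an equivalence
\[
\cW(\sM_d,\beta^e)\simeq\Coh(\LocSys^e,\alpha^d).
\]
For $d$ prime to $n$ and arbitrary $e$, there is a fully faithful functor from
the left side to the right side.
\end{introthm}

Thus degree and $B$-field are exchanged, as in \cite{HT}. The second assertion
includes the case $e=0$, where the left side is the untwisted wrapped category.

\subsubsection{Automorphic sheaves and microsheaves}

Let $\Shv_{\Nilp}(\Bun^d)$ be the category of sheaves, in the classical
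topology and with no finiteness condition, whose singular support is
nilpotent. Microlocalization gives a functor
\[
r:\Shv_{\Nilp}(\Bun^d)\to\msh_{\Nilp}(\Higgs^{d,s}).
\]
We call a sheaf \emph{semi-cuspidal} if its constant terms vanish in the
degrees that occur as Harder--Narasimhan types (Definition \ref{d:sc}).

\begin{introthm}\label{it:kirwan}
The functor $r$ restricts to an equivalence from the semi-cuspidal objects of
$\Shv_{\Nilp}(\Bun^d)$ to $\msh_{\Nilp}(\Higgs^{d,s})$. The inverse of this
equivalence is left adjoint to $r$.

If $e$ is prime to $n$, every sheaf with central character $e$ is cuspidal, and
therefore
\[
r:\Shv_{\Nilp}(\Bun^d)_e\xrightarrow{\ \simeq\ }\msh_{\Nilp}(\Higgs^{d,s})_e.
\]
\end{introthm}

Theorem \ref{it:hms} follows from this and the Betti Langlands equivalence.
Theorem \ref{it:kirwan} itself does not use that equivalence.

\subsubsection{General reductive groups}

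Half of Theorem \ref{it:kirwan} holds for every group, and for sheaves with
arbitrary singular support.

\begin{introthm}\label{it:cusp}
Let $G$ be a connected reductive group, and let $\cF,\cF'$ be sheaves on
$\Bun_G$ with $\cF$ semi-cuspidal. Then
\[
\Hom(\cF,\cF')\xrightarrow{\ \simeq\ }
\Gamma\big(\Higgs_G^{ss},\mhom(\cF,\cF')\big).
\]
In particular, microlocalization to the semistable locus is fully faithful on
cuspidal sheaves.
\end{introthm}

This applies to the Hecke eigensheaves attached to irreducible local systems,
which are cuspidal and perverse \cite[\S 11]{FR}.

\begin{rem}
Two things are left open. When $e$ is not prime to $n$, we describe the image
of the functor in Theorem \ref{it:hms} only in automorphic terms. Also, we
treat only the direction of mirror symmetry that has $SL_n$ on the $A$-side.
\end{rem}

\subsection{Relation to earlier work}

\subsubsection{}

The closest earlier work is that of Shende \cite{Sh}. He attached microsheaves
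on the stable nilpotent cone to smooth Hitchin fibers, computed their
morphisms, and proposed them as a source of Hecke eigensheaves. Theorem
\ref{it:kirwan} shows that all microsheaves on the stable nilpotent cone extend
canonically to $\Bun^d$. We know of no earlier proof of Theorem \ref{it:hms}
for any $n,g\geq2$.

The Dolbeault conjecture studied in \cite{PT,To} is a different statement: it
compares coherent sheaves on two Hitchin spaces.

\subsubsection{}

Theorem \ref{it:kirwan} is a form of Kirwan surjectivity. Its models are the
window theorem for coherent sheaves \cite{HL1} and, above all, the theorem of
McGerty and Nevins for algebraic $D$-modules \cite{MN}. Microsheaves on
hypertoric varieties are studied in \cite{CGH}. The algebraic arguments use a
sheaf of microlocal differential operators, which is not available for
topological sheaves of infinite rank. Such sheaves cannot be avoided here,
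since the generators of the wrapped category have infinite rank.

\subsubsection{}

We use several ideas of others. Constant terms are treated as hyperbolic
localizations following Drinfeld and Gaitsgory \cite{DG}. Proposition
\ref{p:hl} is an analogue for $\mhom$ of the hyperbolic localization formula in
Donaldson--Thomas theory \cite{De}. The auxiliary real variable and the
separation argument of \S\ref{ss:separation} come from Tamarkin \cite{Ta}. The
doubling theorem is due to Guillermou \cite{Gu}, Nadler--Shende \cite{NS} and
Kuo--Li \cite{KL}. Twisted forms of the Langlands equivalence like the one in
\S\ref{ss:twisted} appear in \cite{GLC5}.

\subsection{Outline of the argument}

\subsubsection{}

In Part 1 we prove Theorem \ref{it:cusp}. On a suitable chart, an unstable
stratum is swept out by the attracting set of a torus action. The local
cohomology of $\mhom$ along it is therefore computed by a hyperbolic
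localization, and we show that this vanishes when the corresponding constant
term does.

\subsubsection{}

In Part 2 we start from a microsheaf $F$ on the stable locus and construct a
sheaf. Present an open part of $\Bun^d$ as a quotient $V/H$. The stable
nilpotent cone is compact, so a compact subset of $T^*V$ meets every orbit in
it. Near this subset, the doubling theorem represents $F$ by a sheaf on
$V\times\bR$. That sheaf has unwanted singular support along the edge of the
subset.

The key step is to apply a small Hamiltonian flow that pushes the unwanted part
off the zero level of the moment map. Averaging over $H$ then removes it. Since
$H$ is not compact, the average might acquire new singular support at unstable
points. We control this by showing that the average is semi-cuspidal and
applying Part 1.

\subsubsection{}

In Part 3 we deduce Theorems \ref{it:kirwan} and \ref{it:hms}.

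\section{Notation}

\subsection{Sheaves}

A \emph{sheaf} is a complex of sheaves of $\bC$-vector spaces in the classical
topology, with no boundedness or finiteness condition. Categories are
$\infty$-categories and functors are derived. We use \cite{KS} freely; see
\cite{RS} for unbounded complexes. A sheaf on a stack is a compatible system of
sheaves on its smooth charts. Complex cotangent bundles are identified with
real ones by taking real parts.

\subsection{Microsheaves}\label{ss:msh}

\subsubsection{}

Let $N$ be a manifold. To a conic open set $\Omega\subset T^*N$, assign the
quotient of $\Shv(N)$ by the sheaves whose singular support misses $\Omega$.
The sheaf of categories associated with this presheaf is denoted $\msh$, and
its sections are \emph{microsheaves}.

The sheaf of morphisms between two microsheaves is $\mhom(F,F')$. It is
supported on $\SS(F)\cap\SS(F')$, and the identity section of $\mhom(F,F)$ has
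support exactly $\SS(F)$. For sheaves one has
$\Gamma(T^*N,\mhom(F,F'))=\Hom(F,F')$. See \cite[\S\S4.4, 6.1]{KS}.

\subsubsection{}\label{sss:presentable}

Let $\Lambda\subset T^*N$ be a closed conic subanalytic Lagrangian, and let
$\msh_\Lambda$ consist of the microsheaves supported on $\Lambda$. The
categories $\msh_\Lambda(\Omega)$ are presentable, and the restriction functors
preserve limits and colimits \cite{Na,NS,GPS}. For $\Omega=T^*N$ one recovers
the category of sheaves with singular support in $\Lambda$, which is closed
under limits and colimits in $\Shv(N)$.

Microsheaves and $\mhom$ are compatible with smooth pullback. We define them on
a smooth stack by taking the limit over smooth charts. The assertions of the
preceding paragraph pass to this limit.

\subsubsection{Direct images}

We need the usual formulas for direct images under a microlocal properness
hypothesis (cf.\ \cite[\S6.3]{KS}).

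\begin{lem}\label{l:proper}
Let $q:H\times N\to N$ be a projection of manifolds, $\cK$ a sheaf on
$H\times N$, and $U\subset T^*N$ a conic open set. Suppose that
$\SS(\cK)\cap(T^*H\times U)$ lies over a compact subset of $H$. For $\bp\in U$,
regard $H\times\{\bp\}$ as a subset of $T^*H\times T^*N$ via the zero section.
\begin{enumerate}
\item If $\bp\in\SS(q_!\cK)$, then $\SS(\cK)$ meets $H\times\{\bp\}$.
\item For every sheaf $E$ on $N$ there is an isomorphism, functorial in $\cK$,
\[
\mhom(q_!\cK,E)_{\bp}\simeq
\Gamma\big(H,\mhom(\cK,q^!E)|_{H\times\{\bp\}}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $q$ is proper on the support of $\cK$, these are
\cite[Proposition 5.4.4 and \S4.4]{KS}. In general, exhaust $H$ by relatively
compact open sets $B_j$ and put $\cK_j=\cK\otimes\bC_{B_j\times N}$. For $j$
large, the cones of $\cK_j\to\cK_{j+1}$ and $\cK_j\to\cK$ have no singular
support in $T^*H\times U$, by \cite[Corollary 6.4.5]{KS}. So the cone of
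$q_!\cK_j\to q_!\cK_{j+1}$ has no singular support in $U$. This condition is
stable under colimits, so the cone of $q_!\cK_j\to q_!\cK$ satisfies it too. We
may therefore replace $\cK$ by $\cK_j$.
\end{proof}

\subsection{Bundles}

\subsubsection{}

In this section and in Part 1, $\Bun$ denotes either $\Bun_G$ for a connected
reductive group $G$, or $\Bun^d$ with $G=SL_n$. In the second case, bundles for
parabolic and Levi subgroups are also taken with determinant $\cO(dx)$. We put
$\Higgs=T^*\Bun$, and write $\sh:\Higgs\to A$ for the Hitchin map. Thus
$\Nilp=\sh^{-1}(0)$.

\subsubsection{Constant terms}

Let $P\subset G$ be a proper standard parabolic with Levi quotient $M$, and let
$\nu$ be a degree of $M$-bundles. The correspondence
\[
\Bun\xleftarrow{\ p\ }\Bun_P^\nu\xrightarrow{\ q\ }\Bun_M^\nu
\]
defines the functor $\CT^\nu_!=q_!p^*$ and its right adjoint
$\Eis^\nu_*=p_*q^!$.

We say that $(P,\nu)$ is \emph{destabilizing} if the slope of $\nu$ is positive
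on all roots of the unipotent radical of $P$. For vector bundles, this means
that the successive quotients of the filtration have strictly decreasing
slopes.

\begin{defin}\label{d:sc}
Let $S$ be a manifold. A sheaf $\cF$ on $\Bun\times S$ is \emph{semi-cuspidal}
if $\CT_!^\nu(\cF)=0$ for all destabilizing $(P,\nu)$. It is \emph{cuspidal} if
this holds for all $(P,\nu)$.
\end{defin}

\subsubsection{Unstable strata}\label{sss:hn}

We recall the Harder--Narasimhan stratification \cite{DP,GN,HL2}. An unstable
Higgs bundle has a unique reduction, as a Higgs bundle, of destabilizing type
$(P,\nu)$ for which the induced $M$-Higgs bundle is semistable. The stack of
such reductions of a given type is quasi-compact, and it maps homeomorphically
onto a locally closed substack $Z^\nu\subset\Higgs$.

Each component of $\Higgs$ is the union of an increasing sequence of open
substacks. The first is the semistable locus, and each later one is obtained
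from its predecessor by adding a stratum $Z^\nu$ that is closed in it.

\subsubsection{Charts}\label{sss:charts}

Let $\cU\subset\Bun$ be a quasi-compact open substack and let $D=kx$, with
$k\gg0$. Bundles in $\cU$ with a level structure at $D$ form a smooth
quasi-projective variety $V$ \cite{Va}. The map $a:V\to\Bun$ is a torsor over
$\cU$ for the connected group $H=G(\cO_D)$.

A covector on $V$ is a Higgs field with poles bounded by $D$, and the moment
map $m:T^*V\to\on{Lie}(H)^*$ takes its polar part. In particular,
$m^{-1}(0)=\Higgs\times_{\Bun}V$.

\part{Unstable Higgs bundles and constant terms}

\section{Hyperbolic localization in finite dimensions}

This section does not involve the curve. Its result is used only in
\S\ref{s:unstable}.

\subsection{Statement of the result}

\subsubsection{}

Let $T=\bC^\times$ act algebraically on a smooth quasi-projective variety $V$,
and trivially on a manifold $S$. Let $Y$ be $V\times S$ or its cotangent
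bundle. We write $Y^0$ for the fixed locus, $Y^+$ and $Y^-$ for the attracting
and repelling loci, and
\[
Y\xleftarrow{\ i^\pm\ }Y^\pm\xrightarrow{\ \pi^\pm\ }Y^0
\]
for the natural maps. Put $\hl_*=\pi^+_*i^{+,!}$ and $\hl_!=\pi^+_!i^{+,*}$.

\begin{prop}\label{p:hl}
Let $F$ and $F'$ be $T$-equivariant sheaves on $V\times S$, and let $V'$ be a
component of $V^0$. If $\hl_!(F)$ vanishes on $V'\times S$, then
$\hl_*(\mhom(F,F'))$ vanishes over $V'\times S$.
\end{prop}

\subsection{Linear models}

\subsubsection{}\label{sss:linear}

By the theorems of Sumihiro and Luna, each fixed point has an invariant
neighborhood $W\subset V\times S$, in the classical topology, that is
equivariantly isomorphic to an invariant neighborhood of $0$ in a
representation
\[
E=E_0\oplus E_+\oplus E_-.
\]
Here $E_0$ is fixed and $E_\pm$ has weights of the indicated sign. After
shrinking $W$, we may assume that its projection to $E_0$ is $W\cap E_0$.

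An invariant open set contains every point that flows into it. So the functors
above can be computed on $W$, and then on $E$ after extending by zero.

\subsubsection{}

We need Braden's theorem \cite{Br} without a constructibility hypothesis, so we
include the proof.

\begin{lem}\label{l:braden}
Let $B$ be a manifold with trivial action, and let $F$ be an equivariant sheaf
on $B\times E_+\times E_-$. Then $\pi^+_*i^{+,!}F\simeq\pi^-_!i^{-,*}F$.
\end{lem}

\begin{proof}
We use only the action of $\bR_{>0}\subset T$. For equivariant sheaves on
$B\times E_\pm$, the functors $\pi^\pm_*$ and $\pi^\pm_!$ agree with $*$- and
$!$-restriction to $B$, respectively \cite[Proposition 3.7.5]{KS}.

Let $j$ be the embedding of the complement of $B\times E_+$. Apply
$\pi^-_!i^{-,*}$ to the triangle
\[
i^+_*i^{+,!}F\to F\to j_*j^*F.
\]
The first term becomes $(i^{+,!}F)|_B=\pi^+_*i^{+,!}F$. We must show that the
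third term becomes zero.

Choose invariant Hermitian norms, and let $S_-\subset E_-$ be the unit sphere.
The sheaf $j^*F$ is pulled back from the orbit space $B\times E_+\times S_-$.
Consider the sets
\[
B'\times\{|v_+|<\delta\}\times\{0<|v_-|<\delta\},
\]
where $B'$ runs over the neighborhoods of a point $b\in B$ and $\delta\to0$. An
orbit that meets such a set meets it in an interval. The images of these sets
in the orbit space form a basis of neighborhoods of the compact set
$\{b\}\times\{0\}\times S_-$. Hence the stalk of $j_*j^*F$ at $(b,0,0)$ is the
cohomology of $F$ on that compact set.

The same computation applies to the direct image of
$F|_{B\times(E_-\setminus0)}$ to $B\times E_-$. The two stalks therefore agree,
which says that the $!$-restriction of $i^{-,*}j_*j^*F$ to $B$ vanishes.
\end{proof}

\subsection{Proof of Proposition \ref{p:hl}}

By \S\ref{sss:linear}, we may assume that $F$ and $F'$ are sheaves on $E$ and
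that $\hl_!(F)=0$. By definition, $\mhom(F,F')$ is the Fourier--Sato transform
of the specialization along the diagonal of
\[
\mathcal H=\sHom(\pr_2^*F,\pr_1^!F').
\]
We follow $\hl_*$ through these three operations.

\step{1} Let $T$ act diagonally on $E\times E$. Adjunction and base change, one
factor at a time, give
\[
\hl_*(\mathcal H)=\sHom\big(\pr_2^*\hl_!(F),\pr_1^!\hl_*(F')\big)=0.
\]

\step{2} The specialization is $\mathcal N=(j_*\rho^*\mathcal H)|_{s=0}$, where
\[
\rho:E\times E\times\bR_{>0}\to E\times E,\qquad \rho(y,v,s)=(y+sv,y),
\]
and $j$ is the open embedding into $E\times E\times\bR$.

After an equivariant change of coordinates, $\rho$ is a projection. So
$\hl_*(\rho^*\mathcal H)=0$ by base change. Base change also shows that $\hl_*$
commutes with $j_*$. Finally, Lemma \ref{l:braden} expresses $\hl_*$ through a
$*$-pullback and a $!$-pushforward, so it commutes with restriction to $s=0$.
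We conclude that $\hl_*(\mathcal N)=0$.

\step{3} We take the Fourier--Sato transform in the variable $v$. It commutes
with $!$-pullback and $*$-pushforward in the variable $y$. In the variable $v$,
it exchanges $*$-pushforward along a linear map with $!$-pullback along the
transposed map, and conversely, up to shifts
\cite[Propositions 3.7.13 and 3.7.14]{KS}.

The attracting subspace of $E^*$ is $(E/E_+)^*$. Its inclusion into $E^*$ is
the transpose of $f:E\to E/E_+$. Its projection to $E_0^*$ is the transpose of
$k:E_0\to E/E_+$. So, in the fiber variable, $\hl_*$ on $E^*$ corresponds to
$k^!f_*$ on $E$. Since $f^{-1}(E_0)=E_0\oplus E_+$, base change gives
$k^!f_*=\hl_*$.

Therefore $\hl_*(\mhom(F,F'))$ is, up to a shift, the Fourier--Sato transform
of $\hl_*(\mathcal N)$, which is zero. \qed

\section{Unstable singular support on $\Bun_G$}\label{s:unstable}

\subsection{Formulation of the main result}

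\subsubsection{}

We will need Theorem \ref{it:cusp} with parameters and locally on the Hitchin
base. Let $S$ be a manifold. For an open set $O\subset A\times T^*S$, let
$\Higgs_O$ be its preimage in $\Higgs\times T^*S$, and let $\Higgs^{ss}_O$ be
the semistable part of this preimage.

\begin{thm}\label{t:relative}
Let $\cF$ and $\cF'$ be sheaves on $\Bun\times S$, with $\cF$ semi-cuspidal. For
every open set $O$, restriction gives an isomorphism
\[
\Gamma\big(\Higgs_O,\mhom(\cF,\cF')\big)\xrightarrow{\ \simeq\ }
\Gamma\big(\Higgs^{ss}_O,\mhom(\cF,\cF')\big).
\]
\end{thm}

Theorem \ref{it:cusp} is the case where $S$ is a point and $O=A$.

\begin{cor}\label{c:ss}
If $\cF$ is semi-cuspidal and $\SS(\cF)$ misses $\Higgs_O^{ss}$, then
$\SS(\cF)$ misses $\Higgs_O$.
\end{cor}

Indeed, the theorem shows that the identity section of $\mhom(\cF,\cF)$
vanishes on $\Higgs_O$.

\subsection{Constant terms on a chart}

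\subsubsection{}\label{sss:rees}

Fix $P$ and a chart $V$ as in \S\ref{sss:charts}. Choose a cocharacter
$T\to G\subset H$ with centralizer $M$ that defines $P$. We recall the
resulting picture (cf.\ \cite{DG}).

A $T$-fixed point of $V$ is an $M$-bundle with level structure whose induced
bundle lies in $\cU$. Let $V^{0,\nu}\subset V^0$ be the open and closed subset
where its degree is $\nu$. For the appropriate sign of the cocharacter, the
Rees construction identifies the points attracted to $V^{0,\nu}$ with
$P$-bundles with level structure whose induced $M$-bundle is a point of
$V^{0,\nu}$. The same description, with Higgs bundles in place of bundles,
holds for the action of $T$ on $m^{-1}(0)$.

\begin{lem}\label{l:ct}
For a sheaf $\cF$ on $\Bun\times S$, the restriction of $\hl_!(a^*\cF)$ to
$V^{0,\nu}\times S$ is a shift of the pullback of $\CT^\nu_!(\cF)$.
\end{lem}

\begin{proof}
The attracting locus of $V^{0,\nu}$ is a torsor over
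$\Bun_P^\nu\times_{\Bun_M^\nu}V^{0,\nu}$ for the group of $\cO_D$-points of the
unipotent radical of $P$. This group is an affine space, so the claim follows
by base change.
\end{proof}

\begin{cor}\label{c:limits}
Semi-cuspidal sheaves are closed under limits and colimits.
\end{cor}

\begin{proof}
The functor $\CT_!^\nu$ preserves colimits. By Lemmas \ref{l:ct} and
\ref{l:braden}, the latter applied to the inverse action, $\CT_!^\nu(\cF)=0$ if
and only if $\pi^-_*i^{-,!}a^!\cF$ vanishes on $V^{0,\nu}\times S$ for every
chart. These functors preserve limits.
\end{proof}

\subsection{Proof of Theorem \ref{t:relative}}

Put $\cM=\mhom(\cF,\cF')$. We use a subscript $O$ for the part of a space,
multiplied by $T^*S$, that lies over $O$. By \S\ref{sss:hn}, it suffices to
show that the cohomology of the $!$-restriction of $\cM$ to $Z^\nu_O$ vanishes
for each unstable stratum $Z^\nu$.

Choose a chart such that $Z^\nu$ lies over $\cU$. The sheaf
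$\cM_V=\mhom(a^*\cF,a^*\cF')$ is supported on $m^{-1}(0)\times T^*S$, where it
is the pullback of $\cM$.

Let $Z_M$ be the set of $T$-fixed points of $m^{-1}(0)$ at which the $M$-Higgs
bundle is semistable of degree $\nu$. It is open in the fixed locus of
$m^{-1}(0)$. Let $Z_P\subset m^{-1}(0)$ be the set of points attracted to
$Z_M$. By \S\ref{sss:hn} and \S\ref{sss:rees}, the preimage of $Z^\nu$ in
$m^{-1}(0)$ is
\[
H\times^{P(\cO_D)}Z_P.
\]
So the cohomology in question is, up to a shift, the $P(\cO_D)$-equivariant
cohomology of the $!$-restriction of $\cM_V$ to $Z_{P,O}$. It is enough to show
that the non-equivariant cohomology vanishes.

The Hitchin map is $T$-invariant, so $Z_{P,O}$ is exactly the set of points of
$m^{-1}(0)\times T^*S$ attracted to $Z_{M,O}$. The non-equivariant cohomology
is therefore
\[
\Gamma\big(Z_{M,O},\hl_*(\cM_V)\big).
\]
Since $(P,\nu)$ is destabilizing, Lemma \ref{l:ct} shows that $\hl_!(a^*\cF)$
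vanishes on $V^{0,\nu}\times S$. By Proposition \ref{p:hl}, the sheaf
$\hl_*(\cM_V)$ vanishes over $V^{0,\nu}\times S$, and in particular on
$Z_{M,O}$. \qed

\part{Extension of microsheaves}

\section{Representing a microsheaf on a chart}\label{s:represent}

From now on $G=SL_n$ and $\Bun=\Bun^d$, with $d$ prime to $n$. Semistability
and stability coincide, and we write $\Higgs^s$ for the stable locus.

\subsection{Statement of the result}

The goal of Part 2 is the following theorem.

\begin{thm}\label{t:extend}
For every non-zero $F\in\msh_{\Nilp}(\Higgs^s)$ there is a semi-cuspidal sheaf
$\cF\in\Shv_{\Nilp}(\Bun)$ such that the complex $\Hom(F,r\cF)$ is non-zero.
\end{thm}

In this section we construct a sheaf on $V\times\bR$ from $F$. In
\S\ref{s:average} we average it to obtain $\cF$.

\subsection{The stable locus in a chart}

\subsubsection{}

Fix a chart $V$ such that all of $\Higgs^s$ lies over $\cU$. Let
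$\Omega\subset T^*V$ be the open set where the bundle, with its Higgs field with
poles on $D$, is stable. It is invariant under $H$ and under scaling.

The quotient stack $\Omega/H$ is a $\mun$-gerbe over a quasi-projective variety
\cite{Ni}. Hence $\bar H=H/\mun$ acts freely and properly on $\Omega$. Let
$\Lambda\subset\Omega\cap m^{-1}(0)$ be the preimage of $\Nilp$. The quotient
$\Lambda/\bar H$ is the nilpotent cone of $\sM_d$, which is compact because the
Hitchin map of $\sM_d$ is proper.

We also write $F$ for the pullback of our microsheaf to $\Omega$. It is
supported on $\Lambda$ and is $H$-equivariant.

\subsubsection{An exhaustion function}\label{sss:kappa}

Let $H_c\subset H$ be a maximal compact subgroup, and fix a diffeomorphism of
$H/H_c$ with a Euclidean space. Since this space is contractible, there is a
smooth $H$-equivariant map $\Omega\to H/H_c$. Let $\kappa:\Omega\to\bR_{\geq0}$
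be its composite with the squared norm. Put
$\Lambda_{\leq c}=\Lambda\cap\{\kappa\leq c\}$, and define $\Lambda_{<c}$
similarly.

The map $\Omega\to(\Omega/\bar H)\times H/H_c$ is a fiber bundle with compact
fiber $H_c/\mun$. This gives three properties.
\begin{enumerate}
\item Each $\Lambda_{\leq c}$ is compact.
\item The inclusion $\Lambda_{<1}\subset\Lambda$ is a fiberwise homotopy
equivalence of bundles over $\Lambda/\bar H$.
\item At a point where $\kappa>0$, the restriction of $d\kappa$ to the
$H$-orbit is non-zero.
\end{enumerate}

\subsection{Doubling}

\subsubsection{}

Let $(t,\tau)$ be the coordinates on $T^*\bR$. We identify the part $\{\tau>0\}$
of the cosphere bundle of $V\times\bR$ with $T^*V\times\bR$ by
\[
(\xi,t,\tau)\mapsto(\xi/\tau,t).
\]
Direct image along $V\times\{0\}\to V\times\bR$ turns a microsheaf supported on
$\Lambda$ into a microsheaf supported on the Legendrian $\Lambda\times\{0\}$.
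This operation preserves $\mhom$ \cite[\S4.4]{KS}, and we omit it from the
notation.

We say that a sheaf on $V\times\bR$ is \emph{confined to} a compact set
$\Sigma\subset T^*V\times\bR$ if it has compact support and every non-zero
covector in its singular support has $\tau>0$ and maps to $\Sigma$.

\subsubsection{}

We use the doubling theorem for Legendrians with boundary (\cite{NS,KL}, after
\cite{Gu}) in the following form. It holds for any locally closed conic
subanalytic Lagrangian $\Lambda$ and any microsheaf $F$ supported on it.

\begin{thm}[Doubling]\label{t:doubling}
Let $C\subset C'$ be compact subsets of $\Lambda$, with $C$ in the interior of
$C'$. Let $N\subset T^*V\times\bR$ be a neighborhood of
$\overline{C'\setminus C}\times\{0\}$. For every sufficiently small $\eps>0$
there is a sheaf $F_0$ on $V\times\bR$ such that:
\begin{enumerate}
\item $F_0$ is confined to a compact subset of $(C\times\{0,\eps\})\cup N$;
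\item $F_0$ is isomorphic to $F$ as a microsheaf near $C\times\{0\}$.
\end{enumerate}
\end{thm}

In the references, one doubles a compact piece of a Legendrian along a Reeb
flow and joins the two sheets along the boundary. Here the piece lies between
$C$ and $C'$, and the flow is translation in $t$. The sheets are joined inside
$N$.

\subsection{Moving the edge off the zero level}

We have no useful control of $F_0$ on $N$. We now move $N$ to a region that
averaging over $H$ does not see.

\begin{prop}\label{p:tilt}
There exist $\eps>0$, a compact set $\Sigma\subset\Omega\times\bR$, a sheaf
$F_1$ on $V\times\bR$ confined to $\Sigma$, and a morphism of microsheaves
$c:F_1\to F$ defined near $\Lambda_{\leq1}\times\{0\}$, such that:
\begin{enumerate}
\item $\Sigma\cap\{m=0\}\subset\Lambda_{\leq1}\times\{0,\eps\}$;
\item $c$ is an isomorphism near $\Lambda_{<1}\times\{0\}$.
\end{enumerate}
\end{prop}

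\begin{proof}
\step{1} Let $\psi_u$ be the Hamiltonian flow of $\kappa$, which is defined
near $\Lambda_{\leq3}$ for small $u$. For $Y\in\on{Lie}(H)$, the component
$m_Y$ of the moment map is the Hamiltonian of the action of $Y$. Hence
\[
\frac{d}{du}\Big|_{u=0}m_Y(\psi_u(p))=\pm(Y\kappa)(p).
\]
If $\kappa(p)>0$, this is non-zero for some $Y$, by \S\ref{sss:kappa}(3). Since
$m$ vanishes on $\Lambda$, compactness gives $u_0>0$ such that
\begin{equation}\label{eq:off}
m(\psi_u(p))\neq0\quad\text{for }p\in\Lambda,\ \ 1\leq\kappa(p)\leq3,\ \
0<|u|\leq u_0.
\end{equation}

\step{2} Choose a smooth function $\chi$ that vanishes on $(-\infty,1]$ and has
$\chi'>0$ on $(1,\infty)$. Let $\varphi\geq0$ be a smooth function with compact
support in $\Omega$ that equals $\chi(\kappa)$ near $\Lambda_{\leq3}$. Regard it
as a contact Hamiltonian on $T^*V\times\bR$, cut off in the region $|t|>2$, and
let $\phi_s$ be its flow.

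Take $s$ small and non-zero. Near $\Lambda_{\leq3}\times[-1,1]$, the map
$\phi_s$ covers
\[
p\mapsto\psi_{s\chi'(\kappa(p))}(p),
\]
because $\psi_u$ preserves $\kappa$. Thus $\phi_s$ fixes
$\Lambda_{\leq1}\times[-1,1]$ pointwise. By \eqref{eq:off}, it takes every
other point of $\Lambda_{\leq3}\times[-1,1]$ outside $\{m=0\}$.

\step{3} By \cite[Theorem 3.7]{GKS}, the flow lifts to autoequivalences
$\Phi_s$ of $\Shv(V\times\bR)$. They move singular supports by $\phi_s$ and
preserve compactness of supports. Since $\varphi\geq0$, for one choice of the
sign of $s$ there is a continuation morphism $\Phi_s\to\on{id}$. It is a
microlocal isomorphism away from the support of $\varphi$; see
\cite[\S4]{GKS} and \cite{Ku}. We fix a small $s$ of this sign.

\step{4} Take $C=\Lambda_{\leq2}$ and $C'=\Lambda_{\leq3}$. By Step 2, the
compact set $\overline{C'\setminus C}\times\{0\}$ has a relatively compact
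neighborhood $N$ in $\Omega\times(-1,1)$ such that $\phi_s(\overline N)$ misses
$\{m=0\}$. Apply Theorem \ref{t:doubling} with this $N$ and some $\eps<1$. Put
\[
F_1=\Phi_s(F_0),\qquad
\Sigma=\phi_s\big((C\times\{0,\eps\})\cup\overline N\big).
\]
Let $c$ be the continuation morphism $F_1\to F_0$ followed by the isomorphism
$F_0\simeq F$. Property (1) follows from Step 2 and the choice of $N$. Property
(2) follows from Step 3.
\end{proof}

\section{Averaging}\label{s:average}

\subsection{The construction}

We keep the notation of \S\ref{s:represent}, and we also write $a$ for the map
$V\times\bR\to\Bun\times\bR$. Define
\[
\cG=a_!F_1\in\Shv(\Bun\times\bR).
\]
This sheaf vanishes for $|t|\gg0$. We will show that
$\cF=\cG|_{t=\eps/2}$ satisfies Theorem \ref{t:extend}.

\subsection{Constant terms}\label{ss:separation}

\begin{lem}\label{l:eis}
Let $(P,\nu)$ be destabilizing with $P$ maximal. For every sheaf $B$ on
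$\Bun_M^\nu$, the singular support of $\Eis_*^\nu(B)$ misses $\Higgs^s$.
\end{lem}

\begin{proof}
We use Laumon's compactification $\overline{\Bun}{}_P^\nu$. It classifies exact
sequences
\[
0\to E_1\to E\to E_2\to0
\]
of the given numerical type, in which $E\in\Bun$ and $E_2$ may have torsion.
The map $\bar p$ to $\Bun$ is proper. The map $\bar q$ that remembers
$(E_1,E_2)$ is smooth, and its target is a smooth stack containing
$\Bun_M^\nu$ as an open substack. If $j$ is this open embedding, then
\[
\Eis^\nu_*(B)=\bar p_*\bar q^!j_*B.
\]

Let $(E,\phi)$ lie in the singular support of this sheaf. By the estimates for
smooth pullback and proper direct image, there is a sequence as above such that
$\phi$ annihilates the tangent space $\Ext^1(E_2,E_1)$ to the fiber of $\bar q$.
By Serre duality, this says that $\phi$ induces the zero map
$E_1\to E_2\otimes K_X$. So $\phi$ preserves $E_1$. The slope of $E_1$ exceeds
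$d/n$, so $(E,\phi)$ is unstable.
\end{proof}

\begin{prop}\label{p:G-sc}
The sheaf $\cG$ is semi-cuspidal.
\end{prop}

\begin{proof}
Let $\mathcal A$ be a sheaf on $\Bun$ whose singular support misses $\Higgs^s$.
Then $\SS(a^!\mathcal A)$ misses $\Omega$. Consider the sheaf
\[
\mathcal H=\pr_{\bR,*}\sHom(F_1,\pr_V^!a^!\mathcal A)
\]
on $\bR$. It has compact support, since $F_1$ does.

Non-zero covectors in $\SS(F_1)$ have $\tau>0$, while those in
$\SS(\pr_V^!a^!\mathcal A)$ have $\tau=0$. So the non-characteristic estimate
for $\sHom$ applies \cite[Proposition 5.4.14]{KS}. Combined with the estimate
for proper direct images, it shows that a non-zero covector in
$\SS(\mathcal H)$ must come from a point $(\xi,t,\tau)\in\SS(F_1)$ with
$\tau>0$ and $\xi\in\SS(a^!\mathcal A)$. There is no such point, because the
first condition forces $\xi\in\Omega$.

So $\mathcal H$ is locally constant. Having compact support, it is zero. Taking
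its sections over an open interval $I$, we obtain
\[
\Hom\big(\pr_{\Bun,!}(\cG\otimes\bC_{\Bun\times I}),\mathcal A\big)=0.
\]

Now let $(P,\nu)$ be as in Lemma \ref{l:eis}, and take
$\mathcal A=\Eis^\nu_*(B)$ with $B$ arbitrary. By adjunction and base change,
the restriction of $\CT^\nu_!(\cG)$ to any line $\{b\}\times\bR$ has zero
compactly supported cohomology on every open interval. This forces
$\CT_!^\nu(\cG)=0$.

Finally, in a filtration of any destabilizing type, the first step has slope
greater than $d/n$. By transitivity, the corresponding constant term factors
through one of those just considered.
\end{proof}

\subsection{Singular support}

\subsubsection{}\label{sss:K}

Let $\act$ and $q$ be the action and the projection
$H\times V\times\bR\to V\times\bR$. Put $\cK=\act^!F_1$. By base change,
$a^!\cG=q_!\cK$.

A point of $\SS(\cK)$ over $h\in H$ is given by a covector $(\xi,t,\tau)$ on
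$V\times\bR$ such that $(h\xi,t,\tau)\in\SS(F_1)$. Its component along $H$ is
$m(h\xi)$, in the right-invariant trivialization of $T^*H$.

Suppose that $\xi\in\Omega$ and $\tau\neq0$. Then $\tau>0$ and
$(h\xi/\tau,t)\in\Sigma$. The set $\Sigma$ is compact in $\Omega\times\bR$, and
$H$ acts properly on $\Omega$. So $h$ stays in a compact set, locally uniformly
in $(\xi,t,\tau)$. Thus Lemma \ref{l:proper} applies to $\cK$ near every point
with $\xi\in\Omega$ and $\tau\neq0$.

\begin{prop}\label{p:G-ss}
We have
\[
\SS(\cG)\cap\{\tau\neq0\}\subset
\Nilp\times\big\{t\in\{0,\eps\},\ \tau>0\big\}.
\]
\end{prop}

\begin{proof}
First let $(\xi,t,\tau)\in\SS(a^!\cG)$, with $\xi\in\Omega$ and $\tau\neq0$. By
Lemma \ref{l:proper}(1), we have $\tau>0$, and there is $h\in H$ with
\[
(h\xi/\tau,t)\in\Sigma\cap\{m=0\}.
\]
By Proposition \ref{p:tilt}(1), it follows that $\xi\in\Lambda$ and
$t\in\{0,\eps\}$. This proves the inclusion over the stable locus.

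Now let $O\subset A\times T^*\bR$ be the complement in $\{\tau\neq0\}$ of
$\{0\}\times\{t\in\{0,\eps\},\ \tau>0\}$. It is open, and we have just shown
that $\SS(\cG)$ misses $\Higgs_O^{ss}$. By Proposition \ref{p:G-sc} and
Corollary \ref{c:ss}, it misses $\Higgs_O$.
\end{proof}

\begin{cor}\label{c:F}
The sheaf $\cF=\cG|_{t=\eps/2}$ is semi-cuspidal and has nilpotent singular
support. On $\{\tau>0,\ t<\eps\}$, the microsheaf defined by $\cG$ is the direct
image of $\cF$ along $\Bun\times\{0\}\to\Bun\times\bR$.
\end{cor}

\begin{proof}
Constant terms commute with restriction to $t=\eps/2$, so $\cF$ is
semi-cuspidal.

By Proposition \ref{p:G-ss}, the sheaf $\cG$ is constant in $t$ on
$(-\infty,0)$ and on $(0,\eps)$. It vanishes for $t\ll0$, and hence for all
$t<0$. On $\{t<\eps\}$, restriction to $\{t>0\}$ gives a map
\[
\cG\to\cF\boxtimes\bC_{[0,\eps)}
\]
with fiber $\Gamma_{\{t\leq0\}}(\cG)$. This fiber is supported on $\{t=0\}$.
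Its stalks there vanish, because $-dt\notin\SS(\cG)$. So the map is an
isomorphism.

The map $\cF\boxtimes\bC_{[0,\eps)}\to\cF\boxtimes\bC_{\{0\}}$ is a microlocal
isomorphism on $\{\tau>0\}$, which gives the second assertion. Comparing
singular supports on $\{\tau>0\}$ and using Proposition \ref{p:G-ss} again, we
get $\SS(\cF)\subset\Nilp$.
\end{proof}

\subsection{Proof of Theorem \ref{t:extend}}

It remains to show that $\Hom(F,r\cF)\neq0$. Let $\cM=\mhom(F,r\cF)$, a sheaf on
$\Nilp\cap\Higgs^s$, and let $\cM_\Lambda$ be its pullback to $\Lambda$.

\step{1} We construct a section of $\cM_\Lambda$ over $\Lambda_{<1}$. Let
$\iota:V\times\bR\to H\times V\times\bR$ be the embedding at $1\in H$. Then
$\iota^!\cK=F_1$. Applying $q_!$ to the counit $\iota_!F_1\to\cK$ gives a
morphism of sheaves
\[
u:F_1\to q_!\cK=a^!\cG.
\]
Near $\Lambda_{<1}\times\{0\}$, the source is identified with $F$ by
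Proposition \ref{p:tilt}(2), and the target is identified with the pullback of
$\cF$ by Corollary \ref{c:F}. So $u$ defines a class in the cohomology of
$\cM_\Lambda$ over $\Lambda_{<1}$. (We normalize all pullbacks to $V$ as
$!$-pullbacks.)

\step{2} We show that this class is non-zero. The support of $F$ is non-empty
and $H$-invariant, so it contains a point $p\in\Lambda_{<1}$. Let $\bp$ be the
covector $(p,t=0,\tau=1)$, and let $E$ be a sheaf on $V\times\bR$ that
represents $F$ at $\bp$. We claim that $u$ has a left inverse at $\bp$.

By \S\ref{sss:K} and Lemma \ref{l:proper}(2),
\begin{equation}\label{eq:retraction}
\mhom(q_!\cK,E)_{\bp}=\Gamma\big(H,\mhom(\cK,q^!E)|_{H\times\{\bp\}}\big).
\end{equation}
The sheaf on the right is supported on the set of $h$ with $(hp,0)\in\Sigma$.
Since $m(hp)=0$, Proposition \ref{p:tilt}(1) shows that this set is contained in
the compact set
\[
B_p=\{h\in H\mid hp\in\Lambda_{\leq1}\}.
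\]
Near $B_p\times\{\bp\}$ we have the morphism of microsheaves
\[
\cK=\act^!F_1\xrightarrow{\ c\ }\act^!F\simeq q^!F\simeq q^!E,
\]
in which the middle isomorphism is the equivariant structure of $F$. It is a
section of our sheaf on a neighborhood of its support, and therefore a global
section. By \eqref{eq:retraction}, it defines a germ $b:q_!\cK\to E$ at $\bp$.

To compute $b\circ u$, apply the functoriality in Lemma \ref{l:proper}(2) to
$\iota_!F_1\to\cK$. The equivariant structure is the identity at $1\in H$, so
$b\circ u$ is the germ of $c:F_1\to F\simeq E$ at $\bp$. This is an isomorphism.
Since $F$ is non-zero at $p$, the germ of $u$ at $\bp$ is non-zero.

\step{3} We have shown that $\Gamma(\Lambda_{<1},\cM_\Lambda)\neq0$. The sheaf
$\cM_\Lambda$ is locally constant along $H$-orbits. By \S\ref{sss:kappa}(2), it
follows that $\Gamma(\Lambda,\cM_\Lambda)\neq0$.

The map $\Lambda\to\Nilp\cap\Higgs^s$ is a torsor for the connected group $H$,
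whose cohomology is finite-dimensional. So the direct image of $\cM_\Lambda$
has a finite filtration whose graded pieces are shifts of $\cM$. We conclude
that
\[
\Hom(F,r\cF)=\Gamma(\Nilp\cap\Higgs^s,\cM)\neq0.\qed
\]

\part{Mirror symmetry}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{it:kirwan}}

\subsubsection{}

Let $\mathcal C\subset\Shv_{\Nilp}(\Bun^d)$ be the full subcategory of
semi-cuspidal sheaves. By Theorem \ref{t:relative}, the functor
$r|_{\mathcal C}$ is fully faithful.

The category $\mathcal C$ is presentable, being the kernel of a
colimit-preserving functor between presentable categories. By Corollary
\ref{c:limits} and \S\ref{sss:presentable}, the functor $r|_{\mathcal C}$
preserves limits and colimits. It therefore has a left adjoint $\ell$, and
$\ell\circ r|_{\mathcal C}\simeq\on{id}$.

Let $F$ be a microsheaf in $\msh_{\Nilp}(\Higgs^{d,s})$, and let $F'$ be the
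fiber of the unit $F\to r\ell F$. Then $\ell F'=0$, so $\Hom(F',r\cF)=0$ for
all $\cF\in\mathcal C$. By Theorem \ref{t:extend}, $F'=0$. Hence
$r|_{\mathcal C}$ is an equivalence with inverse $\ell$.

For any $\cF'\in\Shv_{\Nilp}(\Bun^d)$, Theorem \ref{t:relative} now gives
\[
\Hom(\ell F,\cF')=\Hom(r\ell F,r\cF')=\Hom(F,r\cF').
\]
So $\ell$ is left adjoint to $r$ on the whole category.

\subsubsection{}

Let $e$ be prime to $n$, and let $\cF$ have central character $e$. We show that
$\cF$ is cuspidal. By transitivity, it suffices to treat the Levi subgroups
$M=S(GL_{n_1}\times GL_{n_2})$.

The cocharacter $z\mapsto(z^{n_2},z^{-n_1})$ of the center of $M$ defines an
action of $\bC^\times$ by automorphisms of each point of $\Bun_M^\nu$. As
$\bC^\times$ is connected, it acts trivially on the cohomology of the stalks of
any sheaf. But this cocharacter sends a primitive $n$-th root of unity $\zeta$
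to the central element $\zeta^{n_2}$ of $SL_n$. That element acts on
$\CT^\nu_!(\cF)$ by $\zeta^{en_2}\neq1$. Hence $\CT^\nu_!(\cF)=0$. \qed

\subsection{The Langlands equivalence in degree $d$}\label{ss:twisted}

\subsubsection{}

We recall the Betti geometric Langlands theorem
\cite{GLC1,GLC2,GLC3,GLC4,GLC5} for $SL_n$. After choosing a square root of
$K_X$, there is an equivalence
\begin{equation}\label{eq:glc}
\Shv_{\Nilp}(\Bun^0)\simeq
\prod_{e\in\bZ/n}\IndCoh_{\Nilp}(\LocSys^e).
\end{equation}
The right side is compactly generated by the coherent complexes with nilpotent
singular support in the sense of \cite{AG}. The equivalence intertwines the
Hecke action of $\Rep(PGL_n)$ at $x$ with tensor product by the associated
vector bundles. More precisely, it is linear for the spectral action of
\cite{NY}.

\subsubsection{Central characters}

Under \eqref{eq:glc}, the summand with central character $e$ corresponds to the
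factor $\LocSys^e$, up to an overall sign. This is proved in \cite{GLC5} in the
de Rham setting. We indicate why the Betti statement follows.

The stack $\LocSys^e$ is connected, so its structure sheaf has a single central
character. Hecke functors preserve central characters, and they generate all
perfect complexes from the structure sheaf. A coherent complex that receives no
maps from perfect complexes is zero. So the whole factor has this central
character, which can be read off from one non-zero Hecke eigensheaf.
Eigensheaves are regular holonomic with nilpotent singular support
\cite{AGKRRV}, so the Riemann--Hilbert correspondence transports the de Rham
answer.

The signs of $e$ and $d$ do not matter in what follows. An
orientation-reversing homeomorphism of $X$ fixing $x$ identifies
$(\LocSys^e,\alpha)$ with $(\LocSys^{-e},\alpha)$. Duality of local systems
identifies it with $(\LocSys^{-e},\alpha^{-1})$.

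\begin{prop}\label{p:twisted}
For all $e$ there is an equivalence
\[
\Shv_{\Nilp}(\Bun^d)_e\simeq\IndCoh_{\Nilp}(\LocSys^e,\alpha^d).
\]
\end{prop}

\begin{proof}
Twisting bundles by a multiple of $x$, we may assume that $0<d<n$. Geometric
Satake for $GL_n$ at $x$ gives an action of $\Rep(GL_n)$ on the categories
$\Shv_{\Nilp}(\Bun^{k})$, $k\in\bZ$, in which a representation shifts $k$ by
its central weight. These functors preserve nilpotent singular support
\cite{NY} and central characters. The restriction of this action to
$\Rep(PGL_n)$ is the usual Hecke action on $\Bun^0$.

Let $R$ be the $d$-th exterior power of the standard representation, or its
dual, chosen so that its Hecke functor is
\[
\mathsf T:\Shv_{\Nilp}(\Bun^0)_e\to\Shv_{\Nilp}(\Bun^d)_e.
\]
The right adjoint $\mathsf T^R$ is the Hecke functor of $R^*$, so it preserves
colimits. It is conservative, because the trivial representation is a summand
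of $R\otimes R^*$, and hence the identity is a summand of
$\mathsf T\mathsf T^R$.

By the Barr--Beck--Lurie theorem, $\Shv_{\Nilp}(\Bun^d)_e$ is the category of
modules over the monad $\mathsf T^R\mathsf T$. This monad is the action of the
algebra $R^*\otimes R\in\Rep(PGL_n)$. Under \eqref{eq:glc} it becomes tensor
product with an Azumaya algebra on $\LocSys^e$ of class $\alpha^{\pm d}$, whose
modules are the twisted sheaves in question.
\end{proof}

\subsection{Proof of Theorem \ref{it:hms}}

Theorem \ref{it:kirwan} and Proposition \ref{p:twisted} give a fully faithful
functor
\[
\msh_{\Nilp}(\Higgs^{d,s})_e\xrightarrow{\ \ell\ }\Shv_{\Nilp}(\Bun^d)_e
\simeq\IndCoh_{\Nilp}(\LocSys^e,\alpha^d).
\]
It preserves compact objects, because its right adjoint $r$ preserves colimits.
Compact objects of the target are twisted coherent complexes. We obtain a fully
faithful functor
\[
\cW(\sM_d,\beta^e)\to\Coh(\LocSys^e,\alpha^d).
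\]

Suppose that $e$ is prime to $n$. Then $\ell$ is an equivalence, by Theorem
\ref{it:kirwan}. Moreover, $\LocSys^e$ is a smooth Deligne--Mumford stack, so
the singular support condition on coherent complexes is vacuous. The compact
objects of the target are therefore all of $\Coh(\LocSys^e,\alpha^d)$. \qed

\end{document}
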